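# The Kauffman Bracket Skein Module and Hyperbolic Volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kauffman bracket skein module $S(M)$ of a closed 3-manifold, taken over $\mathbb Q(A)$, is a finite dimensional vector space. Its dimension is shown to measure hyperbolic volume. If $\epsilon>0$ and $M$ is a closed hyperbolic 3-manifold of volume $V$ whose injectivity radius is sufficiently large in terms of $\epsilon$, then
$$\exp(V^{1-\epsilon})\le \dim S(M)\le \exp(CV),$$
where $C$ is a universal constant. The number of rigid irreducible $SL_2(\mathbb C)$-characters of $\pi_1(M)$ obeys the same bounds. The characters are constructed by branching the hyperbolic connection along the sublinks of a large geodesic link. The results apply to every exhausting tower of regular covers, and to congruence covers of closed arithmetic manifolds.

## 1. Introduction

A closed hyperbolic 3-manifold has a basic classical measure of size, its volume. It also has a basic quantum measure of size, the dimension of its Kauffman bracket skein module. The first comes from a flat $SL_2(\mathbb C)$-connection, while the second is defined by links and local relations, with no reference to geometry. This paper relates the two.

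Bullock, Frohman and Kania-Bartoszyńska [BFK] proposed skein modules as a means of carrying information between classical and quantum invariants. Their starting point was that the classical limit of the module is the ring of $SL_2(\mathbb C)$-characters [Bu, PS]. They proved that the $h$-adic module of a small manifold is finitely generated. It is now known that the module $S(M)$ over $\mathbb Q(A)$ is finite dimensional for every closed $M$ [GJS, BD], so attention has turned to what its dimension means.

There has been much recent progress on this question. Detcherry, Kalfagianni and Sikora [DKS] compared the dimension with the number of characters under a tameness hypothesis. Gunningham and Safronov [GS] identified a completion of the module with a sheaf theoretic Floer homology. Belletti [Be] bounded the dimension above in terms of a Heegaard diagram, and Detcherry [De] bounded it below by the number of isolated characters.

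To use the last bound one needs a supply of characters. The known general sources are homology and Galois conjugation of the holonomy. They give $\dim S(M)\ge d\,|H^1(M;\mathbb Z/2)|$, where $d$ is the degree of the invariant trace field [De, Corollary 1.9]. This estimate does not see volume, and $d$ does not change on passing to a cover.

We show that volume alone produces characters, in nearly the greatest number possible. If $M$ has volume $V$ and large injectivity radius, then it has at least $\exp(V^{1-\epsilon})$ rigid irreducible characters, while $\dim S(M)\le\exp(CV)$. Thus $\log\dim S(M)$ recovers the volume up to an arbitrarily small error in the exponent. No assumption is made about homology, arithmeticity or incompressible surfaces. The idea is to find a geodesic link with almost $V$ components, and to change the cone angle from $2\pi$ to $6\pi$ along an arbitrary sublink.

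The construction has several antecedents. Along a very short geodesic, the cone angle can be raised above $2\pi$ by hyperbolic Dehn surgery [Th, HK2]. Changing an angle inside a wide tube is an idea of Gromov and Thurston [GT]. It was combined with analysis by Bromberg [Br] and by Fine and Premoselli [FP]. We correct an approximate solution in the manner of Taubes [Ta], using the formula of Matsushima and Murakami [MM, HK1] and the exponential weights of Agmon [Ag]. The use of weighted integrals to remove dependence on volume follows Hamenstädt and Jäckel [HJ]. The upper bound is Belletti's argument with local bookkeeping. The new points are a spectral gap for the branched model, the simultaneous branching along very many long geodesics, and the resulting count.

Section 2 fixes notation and defines sparse links. In Section 3 we prove that a sparse link with $k$ components yields $2^k$ rigid characters. In Section 4 we construct large sparse links and prove the main result, Theorem 2. The last section treats towers of covers and generators of the $h$-adic module.

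## 2. Definitions

Let $M$ be a closed, connected, oriented 3-manifold. The **Kauffman bracket skein module** $S(M)$ is the $\mathbb Q(A)$-vector space spanned by isotopy classes of framed links in $M$, including the empty link, modulo the relations
$$L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=-(A^2+A^{-2})L.$$
The same definition applies to manifolds with boundary.

A character of $\pi_1(M)$ is **rigid** if it comes from an irreducible representation in $SL_2(\mathbb C)$ for which the twisted cohomology $H^1(M;sl_2)$ vanishes. Let $N(M)$ be the number of rigid characters. A rigid character is an isolated, non-central point of the character scheme [We]. Detcherry [De, Theorem 1.5] proves that, for every closed oriented $M$, the dimension of $S(M)$ is at least the sum of the multiplicities of the isolated non-central points of that scheme. Hence
$$N(M)\le\dim S(M).\tag{2.1}$$

By a **bundle** we mean a rank two Hermitian vector bundle with a unitary trivialization of its determinant. A **connection** is an $SL_2(\mathbb C)$-connection, not necessarily unitary. It decomposes as $\nabla=\nabla^u+\Phi$, where $\nabla^u$ is unitary and $\Phi$ is a 1-form with traceless Hermitian values. Unless otherwise stated, forms take values in traceless endomorphisms. They may have mixed degree. We write $|u|$ for the pointwise norm and $\|u\|$ for the $L^2$ norm.

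A connection determines an exterior derivative $d$ on forms and a self-adjoint elliptic operator $D=d+d^*$. For a real Lipschitz function $f$,
$$D(fu)=fDu+(df\wedge u-\iota_{\operatorname{grad}f}\,u),\tag{2.2}$$
and the term in parentheses has pointwise norm $|df|\,|u|$. Consequently, if $\sum f_j^2=1$, then
$$\|Du\|^2=\sum_j\|D(f_ju)\|^2-\sum_j\big\||df_j|\,u\big\|^2.\tag{2.3}$$

Over $\mathbb H^3=SL_2(\mathbb C)/SU(2)$, give the trivial bundle $\mathbb C^2$ its trivial connection, and the norm $v\mapsto|g^{-1}v|$ at the coset of $g$. This is the **standard bundle** $(E_0,\nabla_0)$. The holonomy of an oriented hyperbolic 3-manifold lifts to $SL_2(\mathbb C)$ [Cu]. We fix a lift, so that the standard bundle descends to the manifold.

The **tube** of a primitive closed geodesic of length $\ell>1$ is its closed neighborhood of radius $\log\ell$. The geodesic is **wide** if its distinct lifts to $\mathbb H^3$ are more than $2\log\ell$ apart. In that case the tube is an embedded solid torus.

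Let $0<b<1$. A collection of wide geodesics $\gamma_1,\dots,\gamma_k$, with lengths $\ell_j$ and tubes $T_j$, is a **$(b,Q,L)$-sparse link** if it satisfies three conditions.

- Every $\ell_j$ is at least $L$.
- For every $i$,
$$\sum_{j\ne i}e^{-2b\operatorname{dist}(T_i,T_j)}\le\tfrac12.\tag{2.4}$$
- For every $x\in M$,
$$\sum_je^{-2b\operatorname{dist}(x,T_j)}\le Q.\tag{2.5}$$

Condition (2.4) forces the tubes to be disjoint.

The letter $C$ denotes a positive constant that may change from line to line. It may depend on $b$, $Q$ and a lower bound $\delta$ for the injectivity radius. It never depends otherwise on $M$, on the link, or on $L$.

## 3. Geodesic Links as a Source of Characters

We first recall why the hyperbolic connection is rigid. The value of the constant in the following estimate is important for us.

**Proposition 1** (Matsushima–Murakami). *Every compactly supported form for the standard bundle satisfies $\|D_0u\|\ge\|u\|$.*

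*Proof.* For the standard bundle $\Phi$ is parallel. In suitable orthonormal frames it equals $\frac12\sum\sigma_ie^i$, where the $\sigma_i$ are the Pauli matrices. Write $d=d^u+P$, with $P=\sum e^i\wedge\operatorname{ad}(\sigma_i/2)$. Since $d^2=0$ and $\Phi$ is parallel, the mixed terms cancel and
$$\|D_0u\|^2=\|d^uu\|^2+\|(d^u)^*u\|^2+\langle(PP^*+P^*P)u,u\rangle.$$
In degree 0 the operator $PP^*+P^*P$ is multiplication by 2. In degree 1, regard a form as a $3\times3$ matrix $\omega$. The operator is then $\omega\mapsto2\omega-\omega^T+(\operatorname{tr}\omega)\mathrm{Id}$, with eigenvalues 1, 3 and 4. The Hodge star gives the same eigenvalues in degrees 3 and 2. ∎

Next we describe the branched model. Put
$$X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\tau(\zeta)=\exp(\zeta X/2),\qquad g(r,\zeta)=\tau(\zeta)\begin{pmatrix}e^{r/2}&0\\0&e^{-r/2}\end{pmatrix}.$$
With $\zeta=t+i\theta$, the coset of $g(r,\zeta)$ has cylindrical coordinates $(r,\theta,t)$ about the axis of $\tau$. The metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dt^2$.

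Fix a smooth function $\varphi\ge0$ with $\varphi(r)=0$ for $r\le1$ and $\varphi(r)=r-\log3$ for $r\ge2$. Let $(E_1,\nabla_1)$ be the pullback of the standard bundle under the smooth map
$$(r,\theta,t)\mapsto(\varphi(r),3\theta,3t).$$
It is the trivial flat bundle with a new Hermitian metric. The base keeps its hyperbolic metric.

The columns of $g(r,\zeta)$ and of $g(\varphi(r),3\zeta)$ are unitary frames for $E_0$ and $E_1$. Both frames change sign when $\theta$ increases by $2\pi$. Matching them therefore identifies $E_0$ with $E_1$ over $r\ge2$. There the two connection matrices are
$$\frac12\begin{pmatrix}dr&e^{-r}d\zeta\\e^rd\zeta&-dr\end{pmatrix}\qquad\text{and}\qquad\frac12\begin{pmatrix}dr&9e^{-r}d\zeta\\e^rd\zeta&-dr\end{pmatrix}.$$
Since $|d\zeta|\le Ce^{-r}$ in this region, we obtain
$$\nabla_1=\nabla_0+s,\qquad s=\begin{pmatrix}0&4e^{-r}d\zeta\\0&0\end{pmatrix},\qquad|s|\le Ce^{-2r}.\tag{3.1}$$
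Each covariant derivative of $s$ satisfies a bound of the same kind.

Let $z\in\mathbb C$ act on $\mathbb H^3$ and $E_0$ by $\tau(z)$, and on the fibers of $E_1$ by $\tau(3z)$. This preserves all of the above. For $\operatorname{Re}\lambda>0$ the model thus descends to the solid torus $Y_\lambda=\mathbb H^3/\langle\tau(\lambda)\rangle$. The holonomy of the core has been cubed, although far from the core the connection has hardly changed.

**Proposition 2.** *There is a constant $c_0\in(0,1)$, independent of $\lambda$, such that $\|D_1u\|\ge c_0\|u\|$ for every compactly supported form on $Y_\lambda$.*

*Proof.* Use the flat trivialization of $E_1$, so that forms on $\mathbb H^3$ take values in $sl_2$ and $d$ is the usual derivative. Say that $u$ has *type* $(\kappa,m)\in\mathbb R\times\mathbb Z$ if
$$\tau(z)^*u=e^{i(\kappa\operatorname{Re}z+m\operatorname{Im}z)}\operatorname{Ad}(\tau(3z))\,u\qquad\text{for all }z\in\mathbb C.$$
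Then $|u|$ depends only on $r$. For the rest of the proof, norms are taken over the slab $0\le t\le1$. When two forms of the same type are integrated by parts, the contributions of the two faces of the slab cancel. In particular, the proof of Proposition 1 remains valid.

The compact torus $\mathbb C/\langle2\pi i,\lambda\rangle$ acts unitarily on forms over $Y_\lambda$ and commutes with $D_1$. By Fourier decomposition, it suffices to prove the estimate for forms of a single type that vanish for large $r$, with a constant independent of the type. By Proposition 1 and (3.1), there is an $r_0$ such that
$$\|D_1u\|\ge\tfrac9{10}\|u\|\quad\text{if $u$ is supported in }r\ge r_0.\tag{3.2}$$
Cutting off at large $r$ extends (3.2) to all such $u$ for which $u$ and $D_1u$ are square integrable. Fix a cutoff $\eta(r)$ that vanishes for $r\le r_0$ and equals 1 for $r\ge r_0+1$.

*Step 1: a limiting form.* Suppose the estimate fails. Then there are forms $u_n$, each of some type, with $\|u_n\|=1$ and $\|D_1u_n\|\to0$. Applying (3.2) to $\eta u_n$ shows that the norm of $u_n$ over $r\le r_0+1$ is bounded away from zero. By elliptic estimates and Rellich's theorem, a subsequence converges in $L^2_{\rm loc}$ to a smooth form $u\ne0$ with $\|u\|\le1$ and $D_1u=0$. Each $u_n$ spans a line invariant under the action of $\mathbb C$. The same is then true of $u$, so $u$ has a type $(\kappa,m)$.

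*Step 2: decay.* Apply (3.2) and (2.2) to $\eta\,e^{\frac34\min(r,n)}u$ and let $n\to\infty$. Since $\frac34<\frac9{10}$, we find that $e^{3r/4}u$ is square integrable. The volume element is comparable to $e^{2r}dr\,d\theta\,dt$ for large $r$. The elliptic estimate on unit balls now gives
$$|u|+|du|\le C\Big(\int_{r-1}^{r+1}|u|^2\,dr\Big)^{1/2}=O(e^{-7r/4}).\tag{3.3}$$
This justifies the integration by parts
$$\|du\|^2=-\langle du,d^*u\rangle=-\langle d^2u,u\rangle=0.$$
Thus every homogeneous component of $u$ is closed and coclosed, and we may assume $u$ is homogeneous. The map $u\mapsto *u^\dagger$, where $\dagger$ is the Hermitian adjoint, exchanges closed with coclosed forms and degree $p$ with degree $3-p$. It preserves pointwise norms and negates types. We may therefore assume that $u$ has degree 0 or 1.

*Step 3: a decaying primitive.* We claim that $u=dv$, where $v$ has the same type as $u$ and $|v|=O(e^{-3r/4})$. In degree 0 the claim means that $u=0$.

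Let $Z=\partial_t+i\partial_\theta$, a smooth complex vector field of norm $O(e^r)$. Because $\tau(3z)$ is holomorphic in $z$, the Lie derivative of $u$ along $Z$ is $(i\kappa-m)u$. If $(\kappa,m)\ne(0,0)$, Cartan's formula shows that $v=\iota_Zu/(i\kappa-m)$ is as required.

Suppose the type is $(0,0)$. In the unitary frame over $r\ge2$, the constant section $X$ has the matrix
$$\begin{pmatrix}0&3e^{-r}\\e^r/3&0\end{pmatrix},$$
so its norm is unbounded. If $u$ has degree 0, it is a constant commuting with $X$, hence a multiple of $X$. By (3.3) it is zero.

If $u$ has degree 1, write $u=dv$ on $\mathbb H^3$. Averaging over rotations, we arrange that $\partial_\theta v=\frac{3i}2[X,v]$. Then
$$u(Z)=\partial_tv-\tfrac32[X,v].$$
The right side has zero differential because $u$ has type $(0,0)$. It has the same rotational symmetry as $v$, so it is a constant multiple of $X$. The left side decays, so both sides vanish. Hence $v$ has type $(0,0)$.

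In the unitary frame write
$$v=\begin{pmatrix}v_0&v_1\\v_2&-v_0\end{pmatrix},$$
with entries depending only on $r$. The lower left entry of $u(\partial_r)$ is $v_2'-v_2$. By (3.3), $v_2=ce^r+O(e^{-7r/4})$ for some constant $c$. Subtracting $3cX$ from $v$, we make $c=0$. Next, $[X,v]=\frac23u(\partial_t)=O(e^{-3r/4})$. The first column of $[X,v]$ has entries
$$3e^{-r}v_2-\tfrac13e^rv_1\qquad\text{and}\qquad\tfrac23e^rv_0.$$
So $v_0$ and $v_1$ are also $O(e^{-7r/4})$, and the claim is proved.

Finally, integrate by parts once more. The boundary term at radius $r$ is $O(e^{2r}|u||v|)=O(e^{-r/2})$. Therefore $\|u\|^2=\langle v,d^*u\rangle=0$, a contradiction. ∎

Now let $M$ be a closed oriented hyperbolic 3-manifold of injectivity radius at least $\delta$, containing a $(b,Q,L)$-sparse link $\gamma_1,\dots,\gamma_k$. For the rest of the section, $L$ is assumed large in terms of $b$, $Q$ and $\delta$. Fix a subset $I\subset\{1,\dots,k\}$.

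The lifted holonomy of $\gamma_j$ is conjugate to $\tau(\lambda_j)$ for some $\lambda_j$ with real part $\ell_j$. This identifies $T_j$, with its standard bundle, with the region $r\le\log\ell_j$ of $Y_{\lambda_j}$. For each $j\in I$, replace $E_0$ by $E_1$ over $T_j$. Give the resulting bundle the connection $\nabla$ that equals

- $\nabla_1$ where $r\le\log\ell_j-1$,
- $\nabla_0+\beta s$ on the shell $\log\ell_j-1\le r\le\log\ell_j$, and
- $\nabla_0$ outside these tubes.

Here $\beta(r)$ is a translate of a fixed cutoff function that decreases from 1 to 0.

Both $\nabla_0$ and $\nabla_0+s$ are flat, and $s\wedge s=0$. The curvature of $\nabla$ is therefore $F=d\beta\wedge s$. The tube $T_j$ has volume comparable to $\ell_j^3$, so (3.1) gives
$$\sup_{T_j}|F|\le C\ell_j^{-2},\qquad\int_{T_j}|F|^2\le C\ell_j^{-1}.\tag{3.4}$$

Since $k$ is unbounded, $\|F\|$ need not be small. We need a norm that discounts distant tubes. For $x,y\in M$, let $\psi_x(y)$ be $b$ times the minimum of $\operatorname{dist}(x,y)$ and all sums
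$$\operatorname{dist}(x,T_{j_1})+\operatorname{dist}(T_{j_1},T_{j_2})+\dots+\operatorname{dist}(T_{j_n},y).$$
The function $\psi_x$ vanishes at $x$, is $b$-Lipschitz, and is constant on each tube. Its value on $T_j$ is attained by a chain of distinct tubes ending at $T_j$. Summing over all chains with (2.4) and (2.5), we get
$$\sum_je^{-2\psi_x(T_j)}\le Q\left(1+\tfrac12+\tfrac14+\cdots\right)=2Q.\tag{3.5}$$
For a continuous form $u$ define
$$\|u\|_*=\sup_M|u|+\sup_{x\in M}\|e^{-\psi_x}u\|.$$
This is a complete norm, and $\|u\wedge u'\|_*\le C\|u\|_*\|u'\|_*$. By (3.4) and (3.5),
$$\|F\|_*\le CL^{-1/2}.\tag{3.6}$$

**Proposition 3.** *The operator $D$ of $\nabla$ is invertible. It satisfies $\|u\|\le C\|Du\|$ and $\|u\|_*\le C\|Du\|_*$.*

*Proof.* Choose functions with $f_0^2+\sum_{j\in I}f_j^2=1$ as follows. For $j\in I$, the function $f_j$ is supported in the part $r\le\frac23\log L$ of $T_j$ and equals 1 where $r\le\frac13\log L$. All the gradients are at most $C/\log L$.

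On the support of $f_j$ the connection is $\nabla_1$, and Proposition 2 applies. On the support of $f_0$ it differs from $\nabla_0$ by at most $CL^{-2/3}$, and Proposition 1 applies with that error. Put $b'=(1+b)/2$ and $U=M\setminus\bigcup_{j=1}^kT_j$. For large $L$, formula (2.3) gives
$$\|Du\|^2\ge(b')^2\int_U|u|^2+\frac{c_0^2}4\int_{M\setminus U}|u|^2.\tag{3.7}$$
This proves the first inequality. Being self-adjoint, elliptic and injective, $D$ is invertible.

Let $w=e^{-\psi_x}$. Then $|dw|\le bw$ on $U$, and $dw=0$ almost everywhere on the tubes. By (2.2) and (3.7),
$$\|D(wu)\|\le\|wDu\|+b\Big(\int_U|wu|^2\Big)^{1/2}\le\|wDu\|+\frac b{b'}\|D(wu)\|.$$
Since $b<b'$, it follows that $\|wu\|\le C\|D(wu)\|\le C\|wDu\|$.

It remains to bound $|u(x)|$. On the ball $B$ of radius $\delta/2$ about $x$, there is a unitary frame in which the coefficients of $\nabla$ and their derivatives are uniformly bounded. The interior $W^{1,4}$ estimate and the Sobolev embedding give
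$$|u(x)|\le C\big(\|u\|_{L^2(B)}+\sup_B|Du|\big).$$
As $w\ge e^{-\delta}$ on $B$, the right side is at most $C\|Du\|_*$. ∎

**Proposition 4.** *There is a smooth 1-form $a$ with $\sup|a|\le CL^{-1/2}$ such that $\nabla+a$ is flat.*

*Proof.* We look for a 1-form $a$ and a 3-form $\xi$ with
$$a+\xi=-D^{-1}(F+a\wedge a).$$
The operator $D^{-1}$ takes continuous even forms to continuous odd forms. By Proposition 3 and (3.6), the right side is a contraction of a ball of radius $CL^{-1/2}$ in the norm $\|\cdot\|_*$. Its fixed point is smooth by elliptic regularity.

Apply $D$ to the equation and take the part of degree 2. It says that the curvature of $\nabla+a$ is
$$F+da+a\wedge a=-d^*\xi.$$
The Bianchi identity for $\nabla+a$ gives $dd^*\xi=-[a,d^*\xi]$. Also $D\xi=d^*\xi$, so $\|\xi\|\le C\|d^*\xi\|$. Hence
$$\|d^*\xi\|^2=-\langle[a,d^*\xi],\xi\rangle\le CL^{-1/2}\|d^*\xi\|^2.$$
For large $L$ this forces $d^*\xi=0$. ∎

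Let $\rho_I$ be the holonomy representation of $\nabla+a$.

**Proposition 5.** *The character of $\rho_I$ is rigid, and it determines $I$.*

*Proof.* The operator belonging to $\nabla+a$ differs from $D$ by an operator of norm at most $CL^{-1/2}$. By Proposition 3 it is injective. The Hodge theorem then gives $H^1(M;sl_2)=0$.

Suppose $\rho_I$ is reducible, so that $\nabla+a$ has a parallel line subbundle. Let $v$ be a local unit section of it, and write $\nabla=\nabla^u+\Phi$. The real 1-form $\alpha=\langle\Phi v,v\rangle$ is globally defined. Let $\perp$ denote the component orthogonal to $v$. Then $(\nabla^uv)^\perp=-((\Phi+a)v)^\perp$, and in an orthonormal frame
$$\operatorname{div}\alpha=\sum_i\langle(\nabla^u_i\Phi)_iv,v\rangle-2\sum_i|(\Phi_iv)^\perp|^2+O(|a|).$$
For the standard bundle the first sum is 0 and the second sum is $\frac34-\frac14=\frac12$. By (3.1), therefore,
$$|\operatorname{div}\alpha+1|\le CL^{-1/2}+Ce^{-2r},$$
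where the last term is present only in the tubes $T_j$ with $j\in I$. The average of $e^{-2r}$ over $T_j$ is at most $C\ell_j^{-2}\log\ell_j$. For large $L$ we conclude that $\int_M\operatorname{div}\alpha<0$, which is impossible on a closed manifold. So $\rho_I$ is irreducible.

Now follow $\gamma_j$. Put $n=3$ if $j\in I$ and $n=1$ otherwise. In a suitable $\nabla^u$-parallel unitary frame, parallel transport for $\nabla+a$ is governed by
$$y'=\left(\frac n2\begin{pmatrix}1&0\\0&-1\end{pmatrix}+O(L^{-1/2})\right)y.$$
After one circuit the frame is changed by a diagonal unitary matrix. Every solution grows at exponential rate at most $n/2+CL^{-1/2}$. The cone $|y_2|\le|y_1|$ is forward invariant, and inside it $|y_1|$ grows at rate at least $n/2-CL^{-1/2}$. Thus the spectral radius of $\rho_I(\gamma_j)$ exceeds $e^{\ell_j}$ exactly when $j\in I$. The spectral radius is determined by the trace. ∎

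None of the constants depended on $I$. Letting $I$ range over all subsets gives the following theorem.

**Theorem 1.** *Given $b\in(0,1)$ and $Q,\delta>0$, there is an $L$ with the following property. If a closed oriented hyperbolic 3-manifold $M$ of injectivity radius at least $\delta$ contains a $(b,Q,L)$-sparse link with $k$ components, then $N(M)\ge2^k$.*

## 4. The Skein Module as a Measure of Volume

Throughout this section $M$ is a closed oriented hyperbolic 3-manifold of volume $V$ and injectivity radius at least $\delta$. Fix $L\ge100$, and call a closed geodesic **short** if its length is less than $L$. We begin by showing that wide geodesics are easy to find.

**Proposition 6.** *Let $\gamma$ be a closed geodesic of length at most $\ell_0$, where $\ell_0\ge3$. Its neighborhood of radius $C(\log\ell_0)^2$ contains a primitive closed geodesic of length at most $\ell_0$ that is either short or wide.*

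*Proof.* We first record the following fact.

(∗) *If an essential loop consists of two geodesic arcs, then the closed geodesic in its free homotopy class lies within distance $C$ of the loop.*

To see this, lift the loop to a path from $p$ through $q$ to $gp$, with $g\in\pi_1(M)$. The projections of $p$ and $gp$ to the axis of $g$ bound a segment of length at least $2\delta$, which covers the closed geodesic. Any point $o$ of that segment lies in a subsegment of length $2\delta$. The two planes perpendicular to the axis at the ends of this subsegment have disjoint closures in the compactified $\mathbb H^3$. By compactness, every geodesic arc meeting both planes passes within a distance of $o$ that depends only on $\delta$. The arc $[p,gp]$ meets both planes, and it lies within distance 1 of $[p,q]\cup[q,gp]$. This proves (∗).

Replace $\gamma$ by the primitive geodesic it covers, and call its length $\ell$. Suppose it is neither short nor wide. Then there are points $p,q$ on a lift $\tilde\gamma$, and an element $g$ not preserving $\tilde\gamma$, with $\operatorname{dist}(q,gp)\le2\log\ell$. After translating $q$ and $gp$ by an element of the stabilizer of $\tilde\gamma$, we may assume $\operatorname{dist}(p,q)\le\ell/2$.

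The path from $p$ through $q$ to $gp$ projects to an essential loop of length at most $\ell/2+2\log\ell\le2\ell/3$. By (∗), its geodesic representative lies within $2\log\ell+C$ of $\gamma$. Repeat the construction with the new geodesic. The process stops after at most $C\log\ell_0$ steps. ∎

**Proposition 7.** *Let $0<\epsilon<1$, $b=1-\epsilon/4$ and $Q=10e^2/\epsilon$. Suppose $M$ has at most $V^{1-\epsilon}$ short primitive geodesics, and $V$ is sufficiently large in terms of $\epsilon$ and $\delta$. Then $M$ contains a $(b,Q,L)$-sparse link with at least $\frac12V^{1-\epsilon/2}$ components.*

*Proof.* We construct a single random geodesic and then take independent copies. The notation $o(1)$ refers to $V\to\infty$ with $\epsilon$ and $\delta$ fixed.

Choose $x\in M$ uniformly. Let $B\subset\mathbb H^3$ be the ball of radius $\log V$ about a lift $\tilde x$. Its volume is at least $V^2$ for large $V$. Choose $y$ uniformly in $B$, and then choose $y'$ uniformly in the finite set $\pi_1(M)y\cap B$. The point $y'$ is also uniformly distributed in $B$, and
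$$\Pr(y'=y\mid x)=\frac1{\operatorname{vol}B}\int_B\frac{dy}{\#(\pi_1(M)y\cap B)}\le\frac V{\operatorname{vol}B}\le\frac1V.$$

If $y'\ne y$, the arcs $[y,\tilde x]$ and $[\tilde x,y']$ project to an essential loop of length at most $2\log V$. Straighten it and apply Proposition 6, using a fixed choice for each closed geodesic. The result is a short or wide geodesic $\gamma$ of length at most $2\log V$. By (∗) and Proposition 6, it lies within
$$\Delta=C(\log\log V)^2$$
of the two projected arcs. If $\gamma$ is not short, the same is true of its tube $T$.

Each of the two arcs, traversed from $x$, is an initial piece of the geodesic ray determined by a uniformly distributed unit tangent vector of $M$. The position of such a ray at any fixed time is uniformly distributed in $M$. By considering integer times, we see that the probability that either arc passes within $t\ge0$ of a given point $z$ is at most $Ce^{2t}(\log V)/V$.

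Since $e^{2\Delta}=V^{o(1)}$, any particular geodesic occurs as $\gamma$ with probability at most $V^{-1+o(1)}$. The probability that $y'=y$ or that $\gamma$ is short is therefore at most $V^{-\epsilon+o(1)}<\frac12$. Condition on the complementary event. We then have a random wide geodesic of length at least $L$ whose tube satisfies
$$\Pr(\operatorname{dist}(z,T)\le t)\le pe^{2t},\qquad p=V^{-1+o(1)},$$
for all $z\in M$ and $t\ge0$. It follows that
$$\mathbb E\,e^{-2b\operatorname{dist}(z,T)}\le\int_0^\infty2be^{-2bt}\min(1,pe^{2t})\,dt\le\frac{p^b}{1-b}.\tag{4.1}$$

Take $n=\lceil V^{1-\epsilon/2}\rceil$ independent copies $T_1,\dots,T_n$, and put
$$W(z)=\sum_je^{-2b\operatorname{dist}(z,T_j)},\qquad\mu=V^{-\epsilon/5}.$$
By (4.1), $\mathbb E\,W(z)\le V^{-\epsilon/4+o(1)}\le\mu$. The summands are independent and lie in $[0,1]$, so $\mathbb E\,e^{\nu W(z)}\le\exp(\mu e^\nu)$ for $\nu>0$. Taking $e^\nu=1/\mu$ gives
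$$\Pr\big(W(z)\ge10/\epsilon\big)\le e\mu^{10/\epsilon}=eV^{-2}.$$
The manifold is covered by $CV$ unit balls, and on each of them $W$ is at most $e^2$ times its value at the center. Hence (2.5) holds with probability $1-o(1)$.

Each tube $T_i$ is covered by $C(\log V)^3$ unit balls. Condition on $T_i$ and apply (4.1) at their centers. This shows that the left side of (2.4) has expectation at most $C(\log V)^3\mu=o(1)$. So with probability $1-o(1)$, condition (2.4) fails for at most half of the indices $i$.

Choose an outcome for which both events occur, and discard the bad indices. Discarding tubes only decreases the sums in (2.4) and (2.5), so what remains is a sparse link. ∎

We turn to the upper bound. Belletti's theorem [Be] is stated in terms of the total intersection number of a Heegaard diagram. We repeat his argument, counting intersections with one curve at a time. This saves a factor of $\log V$ in the exponent.

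**Proposition 8.** *We have $\dim S(M)\le\exp(CV)$, where $C$ depends only on $\delta$.*

*Proof.* The Delaunay triangulation of a generic net at a small scale depending on $\delta$ has at most $CV$ tetrahedra, with at most $C$ at each vertex. Neighborhoods $H$ and $H'$ of its 1-skeleton and dual 1-skeleton form a Heegaard splitting, with surface $\Sigma$ of genus $g\le CV$.

Split each vertex into a tree to obtain trivalent spines of $H$ and $H'$. Each has $3g-3$ edges. Let $\alpha_e$ and $\alpha'_f$ be the meridians of their edges. Choose a copy $\Lambda\subset\Sigma$ of the spine of $H$ that meets each $\alpha_e$ once, and use it to frame that spine. All these choices are local, and there are boundedly many local configurations. We may thus assume that each $\alpha'_f$ meets $\Lambda\cup\bigcup_e\alpha_e$ transversely in at most $m$ points, where $m$ depends only on $\delta$.

We use the following standard facts about Jones–Wenzl colorings [Li]; see also [Be, Section 3].

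- The admissible colorings $c$ of the spine give a basis $\phi_c$ of $S(H)$, with $\phi_0$ the empty link. A link meeting each meridian disk at most $n$ times is a combination of colorings with entries at most $n$. The same holds for $H'$.
- The curve $\alpha_e$ acts on $\phi_c$ by the scalar $z_{c(e)}$, where $z_j=-A^{2j+2}-A^{-2j-2}$.
- Let $\Lambda_c\in S(\Sigma\times[0,1])$ be the graph $\Lambda$ colored by $c$. By fusion, the coefficient of $\phi_0$ in $\Lambda_c\phi_{c'}$ is nonzero exactly when $c=c'$.

Fix $n$ divisible by 4, and consider only colorings with entries at most $n$. The product $\Lambda_c\phi_{c'}$ involves colors at most $2n$. Hence a suitable scalar multiple $P_c$ of
$$\Big(\prod_e\prod_{j=1}^{2n}(\alpha_e-z_j)\Big)\Lambda_c$$
satisfies $P_c\phi_c=\phi_0$, and $P_c\phi_{c'}=0$ for $c'\ne c$. It is a combination of diagrams meeting each $\alpha'_f$ at most $2mn$ times.

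Let $x_1,\dots,x_d$ be links that are linearly independent in $S(M)$, isotoped into $H'$. The elements $x_iP_c$ of $S(H')$ are linearly independent. Indeed, gluing in $\phi_{c'}$ sends $x_iP_c$ to $x_i\in S(M)$ if $c=c'$, and to zero otherwise.

These elements lie in a subspace of dimension at most $(2mn+n_0)^{3g-3}$, where $n_0$ does not depend on $n$. Every coloring by even integers in $[n/2,n]$ is admissible, so there are at least $(n/4)^{3g-3}$ choices of $c$. Letting $n\to\infty$ gives $d\le(8m)^{3g-3}$. ∎

Given $\epsilon$ and $\delta$, take $b$ and $Q$ from Proposition 7, and then take $L\ge100$ from Theorem 1. Under the hypotheses of Proposition 7 we get $\log_2N(M)\ge\frac12V^{1-\epsilon/2}$. Combining this with (2.1) and Proposition 8, we arrive at the main result.

**Theorem 2.** *For every $\epsilon\in(0,1)$ and $\delta>0$ there are constants $L$ and $V_0$ with the following property. Let $M$ be a closed oriented hyperbolic 3-manifold of volume $V\ge V_0$ and injectivity radius at least $\delta$. Suppose $M$ has at most $V^{1-\epsilon}$ primitive closed geodesics of length less than $L$. Then*
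$$\exp(V^{1-\epsilon})\le N(M)\le\dim_{\mathbb Q(A)}S(M)\le\exp(CV),$$
*where $C$ depends only on $\delta$.*

## 5. Applications

### 5.1 Volume and covers

A manifold of sufficiently large injectivity radius has large volume and no short geodesics at all. Theorem 2 applies to it with $\delta=1$, and can be read as an estimate of volume from the skein module.

**Corollary 1.** *There is a universal constant $c>0$ such that, for every $\epsilon>0$, every closed oriented hyperbolic 3-manifold $M$ of sufficiently large injectivity radius satisfies*
$$c\log\dim S(M)\le\operatorname{vol}(M)\le\big(\log\dim S(M)\big)^{1+\epsilon}.$$

By residual finiteness, every closed hyperbolic 3-manifold has a nested sequence of finite regular covers whose fundamental groups have trivial intersection. Call such a sequence an **exhausting tower**.

**Corollary 2.** *Let $M$ be a closed oriented hyperbolic 3-manifold. Let $M_i$ be an exhausting tower of covers or, if $M$ is arithmetic, any sequence of distinct congruence covers. Then*
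$$\lim_{i\to\infty}\frac{\log\log\dim S(M_i)}{\log\operatorname{vol}(M_i)}=\lim_{i\to\infty}\frac{\log\log N(M_i)}{\log\operatorname{vol}(M_i)}=1.$$

*Proof.* In an exhausting tower the injectivity radius tends to infinity, so Theorem 2 eventually applies for every $\epsilon$.

For congruence covers, let $\delta$ be the injectivity radius of $M$. By [ABB, Section 5] there is an $\epsilon_0>0$ such that, for each fixed $R$, the part of $M_i$ with injectivity radius below $R$ has volume $O(\operatorname{vol}(M_i)^{1-\epsilon_0})$. A ball of radius $\delta$ centered on a short geodesic lies in this part when $R=L+\delta$. Any ball of radius $\delta$ meets a number of short geodesics bounded in terms of $L$ and $\delta$. So $M_i$ has $O(\operatorname{vol}(M_i)^{1-\epsilon_0})$ short geodesics, and Theorem 2 eventually applies for every $\epsilon<\epsilon_0$. ∎

### 5.2 Generators of the $h$-adic module

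Let $K(M)$ be the skein module over $\mathbb C[[h]]$ defined in [BFK]. It is finitely generated when $M$ is small, but the number of generators is constrained by the volume.

**Corollary 3.** *If $M$ satisfies the hypotheses of Theorem 2, then every generating set of the $\mathbb C[[h]]$-module $K(M)$ has at least $\exp(V^{1-\epsilon})$ elements.*

*Proof.* The quotient $K(M)/hK(M)$ maps onto the ring of characters [Bu, BFK]. Evaluation at the rigid characters maps that ring onto $\mathbb C^{N(M)}$. ∎

Theorem 2 leaves two things open. The loss of $\epsilon$ arises because the estimate of Proposition 1 allows weights $e^{-2b\operatorname{dist}}$ only for $b<1$, whereas balls in $\mathbb H^3$ grow like $e^{2r}$. The hypothesis on short geodesics is present because our construction needs wide tubes. We expect that neither restriction is necessary.

**Conjecture 1.** *There is a constant $c>0$ such that $\dim S(M)\ge\exp(c\operatorname{vol}(M))$ for every closed oriented hyperbolic 3-manifold $M$.*

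One can also ask whether $\log\dim S(M)/\operatorname{vol}(M)$ tends to a universal constant as the injectivity radius tends to infinity.
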